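\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Add}{\operatorname{Add}}
\newcommand{\RO}{\operatorname{RO}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\Pow}{\mathcal P}
\newcommand{\bb}[1]{\mathbb{#1}}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]

\title{Every measurable cardinal can be strongly compact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any class $K$ of supercompact cardinals there is a forcing extension in which $K$ is both the class of measurable cardinals and the class of strongly compact cardinals. In particular, the first $\omega$ measurable cardinals can all be strongly compact, and measurability can coincide with strong compactness in a universe with a proper class of measurable cardinals. This solves the problem left open by the identity crisis theorems of Magidor and Kimchi--Magidor, which cover finitely many cardinals.
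\end{abstract}

\maketitle

\section{Introduction}

Every strongly compact cardinal is measurable. How far can the converse hold?

\subsection*{Previous results}
Magidor \cite{Mag} proved in 1976 that the least measurable cardinal can be strongly compact. Kimchi and Magidor \cite{KM} proved, from $n$ supercompact cardinals with $n$ finite, that the first $n$ measurable cardinals can all be strongly compact. Apter and Cummings \cite{AC} published a proof of a strengthening. Recently Apter, Kaplan and Poveda \cite{AKP} combined the finite theorem with control of the number of normal measures. For $n\geq 2$, these constructions assume that there are no measurable cardinals above the $n$ given ones.

Two problems have remained open; see, for example, the concluding remarks of \cite{Patterns}. Can the first $\omega$ measurable cardinals all be strongly compact? Can there be a proper class of measurable cardinals, all of them strongly compact?

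\subsection*{New results}
We answer both questions positively. For statements about classes we work in G\"odel--Bernays set theory with global choice, which is conservative over ZFC.

\begin{main}\label{A}
Let $K$ be any class of supercompact cardinals. There is a class forcing extension satisfying ZFC in which, for every $\kappa$,
\[
\kappa\in K\iff \kappa\text{ is measurable}\iff\kappa\text{ is strongly compact}.
\]
\end{main}

The class $K$ may contain limit points of itself, and there is no restriction on the other large cardinals of the ground model.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item If ZFC is consistent with infinitely many supercompact cardinals, then it is consistent that the first $\omega$ measurable cardinals exist and are the first $\omega$ strongly compact cardinals.
\item If ZFC is consistent with a proper class of supercompact cardinals, then it is consistent that there is a proper class of measurable cardinals and every measurable cardinal is strongly compact.
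\end{enumerate}
\end{corollary}

\subsection*{The obstacle and the method}
Apter, Cummings and Hamkins \cite{ACH} showed that every $(\kappa,\mu)$-extender witnessing that $\kappa$ is $\mu$-strong can be ``bad'', in the sense that its ultrapower fails to see that $\mu$ is singular. Our problem calls for a more drastic phenomenon of the same kind. Suppose that $\kappa$ is strongly compact and is not a limit of measurable cardinals. If $j\colon V\to M$ has critical point $\kappa$, then $M$ has no measurable cardinals in $[\kappa,j(\kappa))$. So every witness to the strong compactness of $\kappa$ must be wrong about every measurable cardinal that it passes over.

Magidor's iteration of Prikry forcing achieves this for the least measurable cardinal. It cannot be repeated, because Prikry forcing above a strongly compact cardinal destroys its strong compactness. The finite theorem instead composes a supercompactness embedding with one further ultrapower for each measurable cardinal passed over. That argument does not get past a singular limit of measurable cardinals.

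We avoid lifting embeddings to the final model. Instead we place it between two models in which the measurable cardinals above $\kappa$ have disappeared, and apply the following theorem of ZFC.

\begin{main}\label{B}
Let $N^-\subseteq N$ be transitive models of ZFC with the same ordinals, and let $\bb C\in N^-$ be a poset. Let $\kappa\leq\rho$ be regular uncountable cardinals of $N$, and let $\theta\geq\kappa$. Suppose that:
\begin{enumerate}
\item[(a)] every sequence of ordinals of length less than $\rho$ in $N$ belongs to $N^-$;
\item[(b)] in $N$, $\bb C$ is $\kappa$-distributive and $\rho$-cc;
\item[(c)] in $N^-$, $\kappa$ is $\eta$-strongly compact for some $\eta\geq 2^{|\bb C|}$;
\item[(d)] $\bb C$ forces over $N$ that $\kappa$ is $\theta$-strongly compact.
\end{enumerate}
Then $\kappa$ is $\theta$-strongly compact in $N$.
\end{main}

In the application, the measurable cardinals in a long interval above $\kappa$ are destroyed in $N^-$ by nonreflecting stationary sets. Those in $K$ are revived in $N$ by shooting clubs. They are destroyed again by $\bb C$, this time by making $2^{\kappa^+}$ large. The one-cardinal argument applies to the bottom and top models. The first step adds no short sequences and the second has a small chain condition, so Theorem~\ref{B} gives strong compactness in the middle.

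Three ingredients are taken from earlier work. We start from Apter's class version \cite{Apter} of Laver's indestructibility theorem \cite{Laver}. The idea of destroying and reviving a large cardinal is Kunen's \cite{Kunen}. The one-cardinal argument, Lemma~\ref{magidor}, is a product version of an argument of Magidor; see \cite{AC}, and \cite{Zhang} for a similar use of products.

\section{Conventions and standard facts}

Stronger conditions are smaller. The terms $\lambda$-closed, $\lambda$-directed closed, $\lambda$-distributive and $\lambda$-complete refer to families of size less than $\lambda$. A poset is \emph{densely} $\lambda$-closed, or densely $\lambda$-directed closed, if it has a dense subset with that property. We write $\RO(\bb C)$ for the complete Boolean algebra of regular open subsets of a poset $\bb C$. Meets in $\RO(\bb C)$ are intersections. An ultrafilter on this algebra is $\kappa$-complete if it is closed under meets of size less than $\kappa$.

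For an ordinal $\theta\geq\kappa$, a regular uncountable cardinal $\kappa$ is \emph{$\theta$-strongly compact} if there is a fine $\kappa$-complete ultrafilter on $\Pow_\kappa\theta$. A supercompact cardinal $\kappa$ is \emph{indestructible} if it remains supercompact after every $\kappa$-directed closed set forcing.

We use the following facts. For Easton's lemma and the lifting of embeddings, see \cite{Cummings}.

\begin{enumerate}
\item[(F1)] (Apter \cite{Apter}.) There is a class forcing extension satisfying ZFC in which every supercompact cardinal of the ground model is supercompact and indestructible.
\item[(F2)] (Easton's lemma.) Let $\lambda$ be regular and uncountable. If $\bb A$ is $\lambda$-cc and $\bb B$ is densely $\lambda$-closed, then $\bb A$ forces that $\bb B$ is $\lambda$-distributive, and $\bb B$ forces that $\bb A$ is $\lambda$-cc.
\item[(F3)] Let $\kappa$ be $\eta$-strongly compact, and let $\langle X_\xi:\xi<\eta\rangle$ be subsets of a set $X$, any fewer than $\kappa$ of which have a common point. Then some $\kappa$-complete ultrafilter on $X$ contains them all. (Choose $x_\sigma\in\bigcap_{\xi\in\sigma}X_\xi$ and push a fine measure forward along $\sigma\mapsto x_\sigma$.)
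\item[(F4)] If $\kappa$ is $\lambda$-supercompact, then there is a normal fine measure on $\Pow_\kappa\lambda$ in whose ultrapower $\kappa$ is not $\lambda$-supercompact. (Minimize the image of $\kappa$.) In particular, a measurable cardinal $\kappa$ carries a normal measure in whose ultrapower $\kappa$ is not measurable.
\end{enumerate}

\section{Transferring strong compactness}

Let $N$ be a model of ZFC in which $\kappa$ is regular and uncountable. An \emph{$N$-measure on $\Pow_\kappa\theta$} is a fine ultrafilter on the Boolean algebra $\Pow(\Pow_\kappa\theta)^N$ that is closed under intersections of sequences in $N$ of length less than $\kappa$. It need not belong to $N$.

\begin{lemma}\label{average}
Let $\bb C\in N$ be a poset. Suppose that in $N$ there is a $\kappa$-complete ultrafilter $u$ on $\RO(\bb C)$, and that $\bb C$ forces over $N$ that there is an $N$-measure on $\Pow_\kappa\theta$. Then $\kappa$ is $\theta$-strongly compact in $N$.
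\end{lemma}

\begin{proof}
Work in $N$, and let $\dot U$ name such a measure. For $X\subseteq\Pow_\kappa\theta$ let $h(X)\in\RO(\bb C)$ be the Boolean value of ``$\check X\in\dot U$''. Then $h$ is a Boolean homomorphism that preserves meets of size less than $\kappa$, and $h(\{\sigma:\alpha\in\sigma\})=1$ for every $\alpha<\theta$. Hence $h^{-1}[u]$ is a fine $\kappa$-complete ultrafilter.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By (b), any fewer than $\kappa$ dense open subsets of $\bb C$ have a common point. By (c) and (F3), in $N^-$ there is a $\kappa$-complete ultrafilter $E$ on the set $\bb C$ containing every dense open set of $N^-$. Put
\[
u=E\cap\RO(\bb C)^{N^-}.
\]
A regular open set and its Boolean complement are disjoint and have dense open union, so exactly one of them lies in $E$. Since meets are intersections, $u$ is in $N^-$ a $\kappa$-complete ultrafilter on $\RO(\bb C)^{N^-}$.

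Now let $b\in\RO(\bb C)^N$. In $N$, choose an antichain $A\subseteq b$ that is maximal among antichains contained in $b$. Then
\[
b=\{p\in\bb C:\text{every $q\leq p$ is compatible with a member of $A$}\}.
\]
By (b), $|A|<\rho$. By (a), $A\in N^-$, and so $b\in N^-$. Thus $\RO(\bb C)^N=\RO(\bb C)^{N^-}$. By (a) again, every sequence in $N$ of fewer than $\kappa$ members of $u$ lies in $N^-$. So $u$ is a $\kappa$-complete ultrafilter on $\RO(\bb C)$ in $N$.

Finally, by (b), forcing with $\bb C$ over $N$ does not change $\Pow_\kappa\theta$. The measure provided by (d) therefore restricts to an $N$-measure on $\Pow_\kappa\theta$. Apply Lemma~\ref{average}.
\end{proof}

\section{The forcing}

In this section and the next, $V$ is an arbitrary ground model.

\subsection*{The factors}
Let $\delta$ be a Mahlo cardinal. A condition in $\bb S_\delta$ is a pair $(\alpha,s)$ such that
\begin{itemize}
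\item $\alpha<\delta$, and $s\subseteq\alpha+1$ is a set of inaccessible cardinals;
\item $s\cap\beta$ is nonstationary in $\beta$ for every inaccessible $\beta\leq\alpha$.
\end{itemize}
We call $\alpha$ the \emph{height} of the condition. The order is end extension: $(\alpha',s')\leq(\alpha,s)$ if $\alpha'\geq\alpha$ and $s'\cap(\alpha+1)=s$.

A condition in $\bb T_\delta$ is a triple $(\alpha,s,c)$, where $(\alpha,s)\in\bb S_\delta$ and $c$ is a closed subset of $\alpha+1$ that contains $0$ and $\alpha$ and is disjoint from $s$. The order is end extension of both $s$ and $c$. Both posets have size $\delta$. Let $\pi(\alpha,s,c)=(\alpha,s)$.

\begin{lemma}\label{factors}
\leavevmode
\begin{enumerate}
\item $\bb T_\delta$ is $\delta$-directed closed, and $\pi\colon\bb T_\delta\to\bb S_\delta$ is a projection.
\item For each infinite cardinal $\mu<\delta$, the conditions of height greater than $\mu$ form a dense $\mu^+$-directed closed subset of $\bb S_\delta$.
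\item $\bb S_\delta$ adds no sequences of ordinals of length less than $\delta$. It forces that the union $S$ of the generic sets $s$ is stationary in $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both posets compatible conditions are comparable, so directed sets are chains. For closure it is enough to consider a chain with no strongest member. Let $\alpha$ be the supremum of its heights.

(1) For such a chain in $\bb T_\delta$ of size less than $\delta$, the set $\bigcup c$ is club in $\alpha$ and disjoint from $\bigcup s$. So $(\alpha,\bigcup s,\bigcup c\cup\{\alpha\})$ is a lower bound, which we call canonical. The map $\pi$ preserves order and the trivial condition. If $(\beta',s')\leq\pi(\beta,s,c)$, then $(\beta'+1,s',c\cup\{\beta'+1\})$ extends $(\beta,s,c)$ and projects below $(\beta',s')$.

(2) Density is clear. For a chain of at most $\mu$ conditions of height greater than $\mu$, we have $\cf(\alpha)\leq\mu<\alpha$. So $\alpha$ is not inaccessible, and $(\alpha,\bigcup s)$ is a lower bound.

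(3) The first assertion follows from (1). Suppose that $q$ forces $\dot C$ to be club in $\delta$. Build a descending sequence $t_\xi=(\alpha_\xi,s_\xi,c_\xi)$, $\xi<\delta$, in $\bb T_\delta$. Start with $\pi(t_0)\leq q$, take canonical lower bounds at limits, and arrange that $\pi(t_{\xi+1})$ forces $\dot C$ to meet $(\alpha_\xi,\alpha_{\xi+1})$. Since $\delta$ is Mahlo, there is an inaccessible $\beta<\delta$ with $\alpha_\beta=\beta$. Then $(\beta,s_\beta\cup\{\beta\})$ is a condition below $\pi(t_\xi)$ for every $\xi<\beta$. It forces $\beta\in\dot C\cap\dot S$.
\end{proof}

\subsection*{The product}
Let $A$ be a class of measurable cardinals and $K$ a class of ordinals. For $\delta\in A$ put
\[
\bb Q_\delta=
\begin{cases}
\bb T_\delta\times\Add(\delta^+,1)&\text{if }\delta\in K,\\
\bb S_\delta&\text{if }\delta\notin K.
\end{cases}
\]
The factor $\Add(\delta^+,1)$ serves only to force $2^\delta=\delta^+$.

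Let $\bb P(A,K)$ be the Easton product of these posets. A condition is a set function $p$ with $p(\delta)\in\bb Q_\delta$, whose domain is contained in $A$ and is bounded below every inaccessible cardinal. Missing coordinates are regarded as trivial, and the order is coordinatewise. Subscripts such as $\leq\mu$ and $>\mu$ denote restrictions of the product, or of a generic filter, to those coordinates.

\begin{lemma}\label{product}
Let $\bb P=\bb P(A,K)$.
\begin{enumerate}
\item If $\mu$ is an infinite cardinal below every member of $A$, then $\bb P$ is densely $\mu^+$-directed closed.
\item If $\delta$ is Mahlo and $A\subseteq\delta$, then $\bb P\subseteq V_\delta$ and $\bb P\times\bb P$ is $\delta$-cc.
\item $\bb P$ preserves ZFC. Let $G$ be generic, let $\mu$ be an infinite cardinal of $V$, and let $\chi=(2^{2^\mu})^V$. Then every $\chi$-sequence of ordinals in $V[G]$ belongs to $V[G_{\leq\mu}]$, and $|\Pow(\mu)|\leq\chi$ holds in both models.
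\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the conditions in which every nontrivial coordinate of type $\bb S_\delta$ has height greater than $\mu$. A union of at most $\mu$ permitted domains is permitted. Now apply Lemma~\ref{factors} coordinatewise.

(2) Domains are bounded in $\delta$, so $\bb P\subseteq V_\delta$. Consider pairs $(p_\xi,q_\xi)$ for $\xi<\delta$. For inaccessible $\xi$, the pair $(p_\xi\restriction\xi,q_\xi\restriction\xi)$ lies in $V_\xi$. By Fodor's lemma it is constant on a stationary set. Choose $\xi<\xi'$ in this set with $p_\xi,q_\xi\in V_{\xi'}$. Then $(p_\xi\cup p_{\xi'},q_\xi\cup q_{\xi'})$ is a common extension of the two pairs.

(3) We have $\bb P\cong\bb P_{\leq\mu}\times\bb P_{>\mu}$, and the first factor is a set of size at most $2^\mu$. Every measurable cardinal above $\mu$ exceeds $\chi^+$, so by (1) the second factor is densely $\chi^{++}$-closed. As $\mu$ is arbitrary, Easton's standard argument for class products \cite[Chapter 15]{Jech} applies. It shows that ZFC is preserved and that the second factor adds no $\chi$-sequences over $V[G_{\leq\mu}]$. Finally, there are at most $\chi$ nice $\bb P_{\leq\mu}$-names for subsets of $\mu$.
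\end{proof}

\begin{lemma}\label{kill}
Let $G$ be generic for $\bb P=\bb P(A,K)$. If $\delta$ is measurable in $V[G]$, then $\delta$ is measurable in $V$ and $\delta\notin A\setminus K$.
\end{lemma}

\begin{proof}
The cardinal $\delta$ is Mahlo in $V$. By Lemma~\ref{product}(3), it is measurable in $V[G_{\leq\delta}]$.

Suppose that $\delta\in A\setminus K$. Then $V[G_{\leq\delta}]=V[S][G_{<\delta}]$, where $S$ is the set added by $\bb S_\delta$. By Lemma~\ref{factors}(3), $V[S]$ has the same $V_\delta$ as $V$, and in $V[S]$ the set $S$ is stationary and $\delta$ is Mahlo. By Lemma~\ref{product}(2), applied in $V[S]$, the poset $\bb P_{<\delta}$ is $\delta$-cc there. So $S$ is stationary in $V[G_{\leq\delta}]$. Since $\delta$ is measurable in this model, $S$ reflects there at some inaccessible $\beta<\delta$. But $\beta$ is inaccessible in $V$, so $V$ contains a club of $\beta$ disjoint from $S$. This is a contradiction.

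Suppose next that $\delta$ is not measurable in $V$. Then $\delta\notin A$, so some $p\in\bb P_{<\delta}$ forces that a name $\dot U$ is a nonprincipal $\delta$-complete ultrafilter on $\delta$. We use a well-known splitting argument in $V$. No $r\leq p$ decides ``$\check X\in\dot U$'' for every $X\subseteq\delta$, since its decisions would form a measure in $V$.

Choose $X_\xi,p_\xi,q_\xi$ by recursion on $\xi<\delta$. At stage $\xi$, the condition $p$ forces that some $\alpha<\delta$ satisfies
\[
\forall\zeta<\xi\ \ (\check X_\zeta\in\dot U\iff\alpha\in\check X_\zeta).
\]
Take $r\leq p$ deciding such an $\alpha$. Then $r$ decides ``$\check X_\zeta\in\dot U$'' for every $\zeta<\xi$. Choose $X_\xi\subseteq\delta$ and $p_\xi,q_\xi\leq r$ such that $p_\xi\Vdash\check X_\xi\in\dot U$ and $q_\xi\Vdash\check X_\xi\notin\dot U$.

If $\zeta<\xi$, then $p_\xi$ and $q_\xi$ make the same decision about $X_\zeta$, while $p_\zeta$ and $q_\zeta$ make opposite decisions. So the pairs $(p_\xi,q_\xi)$ form an antichain of size $\delta$ in $\bb P_{<\delta}\times\bb P_{<\delta}$. This contradicts Lemma~\ref{product}(2).
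\end{proof}

\section{The one-cardinal argument}

\begin{lemma}\label{magidor}
Suppose that $\kappa$ is supercompact, $2^\kappa=\kappa^+$, $\theta\geq\kappa$, and there is no measurable cardinal in $(\kappa,\theta]$. Let $A$ be the set of measurable cardinals below $\kappa$. Let $K\subseteq A$ consist of cardinals that are supercompact in $V_\kappa$. Then $\bb P=\bb P(A,K)$ forces that $\kappa$ is $\theta$-strongly compact.
\end{lemma}

\begin{proof}
Let $G$ be generic for $\bb P$. By Lemma~\ref{product}(2), $|\bb P|\leq\kappa$ and $\kappa$ is regular in $V[G]$. Let $\bb S=(\bb S_\kappa)^V$. We verify the two hypotheses of Lemma~\ref{average} for the model $V[G]$ and the poset $\bb S$.

\smallskip
\emph{Step 1. In $V[G]$ there is a $\kappa$-complete ultrafilter on $\RO(\bb S)$.}

By (F4), let $i\colon V\to M_0$ be the ultrapower by a normal measure on $\kappa$ such that $\kappa$ is not measurable in $M_0$. Then $i(\bb P)\cong\bb P\times\bb R_0$, where all coordinates of $\bb R_0$ lie strictly above $\kappa$.

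In $M_0$ the poset $\bb R_0\times i(\bb S)$ has size $i(\kappa)$. It is densely $\kappa^+$-closed there, by Lemmas~\ref{factors}(2) and~\ref{product}(1). Since $M_0$ is closed under $\kappa$-sequences, it is densely $\kappa^+$-closed in $V$. The number of its dense subsets in $M_0$, counted in $V$, is at most
\[
|i(2^\kappa)|=|i(\kappa^+)|\leq(\kappa^+)^\kappa=\kappa^+.
\]
So we can build in $V$ an $M_0$-generic filter $R_0\times F$ for it.

The filter $G$ is generic over $M_0[R_0\times F]\subseteq V$. Hence $G\times R_0\times F$ is $M_0$-generic. Since $i$ fixes $\bb P$ pointwise, it lifts in $V[G]$ to
\[
i\colon V[G]\to M_0[G\times R_0],
\]
and $F$ is generic for $i(\bb S)$ over the target model. Put
\[
u=\{b\in\RO(\bb S)^{V[G]}:i(b)\cap F\neq\varnothing\}.
\]
This is an ultrafilter in $V[G]$. Suppose that $\gamma<\kappa$ and that $\langle b_\xi:\xi<\gamma\rangle\in V[G]$ is a sequence from $u$. Its image under $i$ is $\langle i(b_\xi):\xi<\gamma\rangle$, which therefore lies in $M_0[G\times R_0]$. By genericity, $F$ meets $\bigcap_{\xi<\gamma}i(b_\xi)=i(\bigcap_{\xi<\gamma}b_\xi)$. So $u$ is $\kappa$-complete.

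\smallskip
\emph{Step 2. Forcing with $\bb S$ over $V[G]$ yields a $V[G]$-measure on $\Pow_\kappa\theta$.}

In $V$ let $\lambda=2^{2^{|\theta|}}$. There is no measurable cardinal in $(\kappa,\lambda]$. By (F4), choose $j\colon V\to M_1$ with critical point $\kappa$ such that $j(\kappa)>\lambda$, $M_1$ is closed under $\lambda$-sequences, and $\kappa$ is not $\lambda$-supercompact in $M_1$.

By closure, $\kappa$ is measurable in $M_1$, and $M_1$ has no measurable cardinal in $(\kappa,\lambda]$. Moreover $\kappa\notin j(K)$, because the members of $j(K)$ are supercompact in $(V_{j(\kappa)})^{M_1}$. Therefore
\[
j(\bb P)\cong\bb P\times\bb S\times\bb R_1,
\]
where all coordinates of $\bb R_1$ lie above $\lambda$. The poset $\bb R_1$ is densely $\lambda^+$-closed in $M_1$, and hence in $V$.

Let $S$ be any $V[G]$-generic filter for $\bb S$, and let $R_1$ be $V[G][S]$-generic for $\bb R_1$. Lift $j$ to
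\[
j\colon V[G]\to M_1[G\times S\times R_1].
\]
The set $j[\theta]$ lies in $M_1$ and has size less than $j(\kappa)$ there. So
\[
U=\{X\in\Pow(\Pow_\kappa\theta)^{V[G]}:j[\theta]\in j(X)\}
\]
is a $V[G]$-measure on $\Pow_\kappa\theta$.

Since $|\bb P|\leq\kappa$, counting names shows that $\Pow(\Pow_\kappa\theta)^{V[G]}$ has size at most $\lambda$ in $V[G]$. Since $|\bb P\times\bb S|\leq\kappa$, (F2) shows that $\bb R_1$ adds no $\lambda$-sequences over $V[G][S]$. Hence $U\in V[G][S]$, as required.
\end{proof}

\section{Proof of Theorem~\ref{A}}

By (F1), pass to an extension $W$ in which every member of $K$ is supercompact and indestructible. Let $I$ be the class of measurable cardinals of $W$. \emph{All posets in this section are defined in $W$.} Let $G$ be $W$-generic for $\bb P(I,K)$. We show that $W[G]$ is the required model.

It satisfies ZFC by Lemma~\ref{product}(3). By Lemma~\ref{kill}, each of its measurable cardinals belongs to $K$. Since strongly compact cardinals are measurable, it remains to show that every $\kappa\in K$ is strongly compact in $W[G]$.

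Fix $\kappa\in K$ and a cardinal $\theta>\kappa$ of $W$. In $W$ put
\[
\bb C=\Add(\kappa^+,\theta),\qquad \nu=|\bb C|,\qquad \rho=(2^\kappa)^+.
\]
Choose $\eta\geq(2^{2^\nu})^W$ so large that $W[G]$ and $W[G_{\leq\eta}]$ have the same sets of rank less than $\theta+\omega$. It suffices to show that $\kappa$ is $\theta$-strongly compact in
\[
N=W[G_{\leq\eta}].
\]

\subsection*{The lower model}
Factor $\bb P(I,K)_{\leq\eta}$ as $\bb L\times\bb Q\times\bb U$, where
\[
\bb L=\bb P(I\cap\kappa,K),\quad
\bb Q=\bb T_\kappa\times\Add(\kappa^+,1),\quad
\bb U=\bb P(I\cap(\kappa,\eta],K).
\]
Write $G_{\leq\eta}=G_{<\kappa}\times g\times H$ accordingly. Let
\[
\bb U^-=\bb P(I\cap(\kappa,\eta],\varnothing).
\]
There is a projection from $\bb U$ to $\bb U^-$. At a coordinate $\delta\in K$ it discards the $\Add(\delta^+,1)$ component and applies $\pi$. At the other coordinates it is the identity. Let $H^-$ be the filter generated by the image of $H$. It is generic for $\bb U^-$ over $W[G_{<\kappa}\times g]$. Put
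\[
N^-=W[G_{<\kappa}\times g\times H^-]\subseteq N.
\]

We shall check the hypotheses of Theorem~\ref{B}. Both (c) and (d) come from the next lemma. It is the reason for using a product: we can force with $\bb L$ last, after using the indestructibility of $\kappa$ in $W$.

\begin{lemma}\label{ends}
Let $\bb X\in W$ be densely $\kappa^+$-directed closed in $W$. Suppose that $G_{<\kappa}\times g\times X$ is $W$-generic for $\bb L\times\bb Q\times\bb X$. If $\gamma\geq\kappa$ and $W[g\times X]$ has no measurable cardinal in $(\kappa,\gamma]$, then $\kappa$ is $\gamma$-strongly compact in $W[G_{<\kappa}\times g\times X]$.
\end{lemma}

\begin{proof}
The poset $\bb Q\times\bb X$ is densely $\kappa$-directed closed in $W$. So $\kappa$ is supercompact in $W[g\times X]$, and this model has the same $V_\kappa$ as $W$. In particular, its measurable cardinals below $\kappa$ are the members of $I\cap\kappa$, and it computes $\bb P(I\cap\kappa,K\cap\kappa)$ to be $\bb L$. The members of $K\cap\kappa$ are supercompact in this common $V_\kappa$, because they are supercompact in $W$.

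The poset $\Add(\kappa^+,1)\times\bb X$ adds no $\kappa$-sequences over $W$, and it adds a surjection from $\kappa^+$ onto $\Pow(\kappa)^W$. So it forces $2^\kappa=\kappa^+$. The remaining factor $\bb T_\kappa$ has size $\kappa$ and preserves this equation. Now apply Lemma~\ref{magidor} in $W[g\times X]$, over which $G_{<\kappa}$ is generic.
\end{proof}

\subsection*{Hypothesis (a)}
In $W$ we have $|\bb L\times\bb Q|<\rho$. Every coordinate of $\bb U$ exceeds $\rho$, so $\bb U$ is densely $\rho$-closed. By (F2), every sequence of ordinals of length less than $\rho$ in $N$ belongs to $W[G_{<\kappa}\times g]\subseteq N^-$.

\subsection*{Hypothesis (b)}
In $W$ the poset $\bb C$ is $\rho$-cc, by the $\Delta$-system lemma. Since $|\bb L\times\bb Q|<\rho$, the product $\bb L\times\bb Q\times\bb C$ is also $\rho$-cc. In $W[H]$ the cardinal $\rho$ is still regular, and this product is still $\rho$-cc by (F2). Hence $\rho$ is regular and $\bb C$ is $\rho$-cc in $N=W[H][G_{<\kappa}\times g]$.

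Forcing over $W$ with $\Add(\kappa^+,1)\times\bb U$ adds no $\kappa$-sequences, so $\bb C$ remains $\kappa^+$-closed afterwards. The model $N$ is a further extension by $\bb L\times\bb T_\kappa$, which has size $\kappa$. By (F2), $\bb C$ is $\kappa^+$-distributive in $N$.

\subsection*{Hypothesis (c)}
The model $W[g\times H^-]$ is an extension of $W$ by $\bb P(I\cap[\kappa,\eta],\{\kappa\})$. By Lemma~\ref{kill}, it has no measurable cardinal in $(\kappa,\eta]$. The poset $\bb U^-$ is densely $\kappa^+$-directed closed by Lemma~\ref{product}(1). So Lemma~\ref{ends}, with $\bb X=\bb U^-$, shows that $\kappa$ is $\eta$-strongly compact in $N^-$. In particular $\kappa$ is regular in $N^-$, and hence in $N$ by (a).

Also, $N^-$ is an extension of $W$ by $\bb P(I\cap(\eta+1),K\cap(\kappa+1))$. Lemma~\ref{product}(3), with $\mu=\nu$, gives
\[
(2^{|\bb C|})^{N^-}\leq(2^{2^\nu})^W\leq\eta.
\]

\subsection*{Hypothesis (d)}
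Let $C$ be any $N$-generic filter for $\bb C$. In $W[g\times H\times C]$ there is an injection of $\theta$ into $\Pow(\kappa^+)$. So this model has no inaccessible cardinal in $(\kappa,\theta]$. The poset $\bb U\times\bb C$ is densely $\kappa^+$-directed closed in $W$. Lemma~\ref{ends}, with $\bb X=\bb U\times\bb C$, shows that $\kappa$ is $\theta$-strongly compact in
\[
W[G_{<\kappa}\times g\times H\times C]=N[C].
\]

\medskip
By Theorem~\ref{B}, $\kappa$ is $\theta$-strongly compact in $N$, and therefore in $W[G]$. Since $\theta$ and $\kappa\in K$ were arbitrary, Theorem~\ref{A} follows. \qed

\section{Two questions}

The proof uses failures of GCH below $\kappa$, since $\kappa$ must remain supercompact when $2^{\kappa^+}$ is made large. The finite theorem is compatible with GCH \cite{AKP}. Is GCH consistent with the first $\omega$ measurable cardinals all being strongly compact?

Like the finite theorem, Theorem~\ref{A} starts from supercompact cardinals. Magidor's theorem for the least measurable cardinal needs only a strongly compact one. Does Theorem~\ref{A} hold for every class $K$ of strongly compact cardinals?

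\end{document}
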